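# Continuity of the Flux and Regularity of the Gradient for Elliptic Equations with Monotone Boundary Conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study solutions of a uniformly elliptic equation $F(D^2u)=0$ whose flux across a hyperplane is tied to their trace by an arbitrary maximal monotone graph. With no convexity or smoothness of $F$, we show that solutions are differentiable up to the hyperplane and that the flux is continuous, with a logarithmic modulus independent of the graph. Even for the Laplacian this modulus is optimal, and solutions need not be $C^1$. For the thin obstacle problem we obtain $C^{1,\alpha}$ estimates, removing the convexity assumption from the known results.

## 1. Introduction

Semipermeable walls, thermostats, unilateral contact and friction all lead to problems of the form
$$-\Delta u=f\ \text{ in }\Omega,\qquad -\partial_\nu u\in\beta(u)\ \text{ on }\partial\Omega,\tag{1.1}$$
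where $\beta\subset\mathbb R\times\mathbb R$ is a maximal monotone graph; see Duvaut and Lions [DL]. Brezis [B] proved that solutions belong to $H^2$ for every $\beta$, and gave Lipschitz bounds under further assumptions. Finer results concern particular graphs, above all the Signorini graph
$$\beta(0)=(-\infty,0],\qquad \beta(t)=\{0\}\ \text{ for }t>0 .\tag{1.2}$$
For this graph solutions are $C^{1,\alpha}$ [C, U], and in fact $C^{1,1/2}$ [AC]. Quasilinear equations in divergence form are treated in [U, DS, AAS]. For fully nonlinear equations, $C^{1,\alpha}$ estimates are due to Milakis and Silvestre [MS2] and to Fernández-Real [FR]. They assume that the operator is convex, which makes solutions semiconvex in the tangential directions. The later theory [RS, CFR] keeps this assumption.

To our knowledge, two basic questions have remained open. For an arbitrary graph, is the gradient continuous, or at least the flux? For the Signorini graph, is convexity of the operator needed? We answer both.

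Write $z=(x,y)\in\mathbb R^n\times\mathbb R$ with $n\ge1$. Let $B_r$ be the ball of $\mathbb R^n$, $Q_r=B_r\times(-r,r)$, $Q_r^\pm=Q_r\cap\{\pm y>0\}$ and $\Pi=\{y=0\}$. Let $F$ be uniformly elliptic with constants $0<\lambda\le\Lambda$ and $F(0)=0$, and let $\varphi\in C^{1,1}(B_1)$. We consider the boundary problem
$$F(D^2u)=0\ \text{ in }Q_1^+,\qquad \sigma:=\partial_yu(\cdot,0^+)\in\beta(u-\varphi)\ \text{ on }B_1,\tag{B}$$
and the interior problem
$$F(D^2u)=0\ \text{ in }Q_1\setminus\Pi,\qquad \sigma:=\tfrac12\big(\partial_yu(\cdot,0^+)-\partial_yu(\cdot,0^-)\big)\in\beta(u-\varphi)\ \text{ on }B_1.\tag{I}$$
We call $\sigma$ the *flux*. Solutions of (B) are extended evenly in $y$, and both problems are understood in the viscosity sense of Section 2. We set
$$K:=\|u\|_{L^\infty(Q_1)}+\|\varphi\|_{C^{1,1}(B_1)},$$
and we call a constant *universal* if it depends only on $n,\lambda,\Lambda$.

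The difficulty is that $\beta$ may jump, even on a dense set. If $u-\varphi$ crossed a level at which $\beta$ jumps, the flux would be discontinuous. For a single jump and the Laplacian, this was excluded by Allen, Lindgren and Petrosyan [ALP] through monotonicity formulas; see also [CF, Appendix B]. Caffarelli, Cagnetti and Figalli [CCF] gave a different argument, in a model of cohesive fracture. If the crossing has nonzero slope, the jump of the flux makes a tangential derivative diverge logarithmically. This contradicts a Lipschitz bound obtained by comparing $u$ with its translates. If the slope is zero, quadratic barriers force the flux to be close to two different values.

We turn this dichotomy into an estimate that holds at every scale and for every graph. If $M(r)$ is the tangential Lipschitz constant of $u$ in $Q_r$ and $\nabla\varphi(0)=0$, then
$$\operatorname*{osc}_{B_{r/20}}\sigma\le C\big(M(r)-M(r/20)+Kr\big).\tag{1.3}$$
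Thus each oscillation of the flux uses up a proportional part of the Lipschitz constant, and the right-hand side telescopes over the scales. This gives our first result.

**Theorem 1.1.** *Let $\beta$ be any maximal monotone graph and let $u$ solve (B) or (I). Then $u$ is Lipschitz in $Q_{1/2}$ with constant $CK$, and its restrictions to $\{y\ge0\}$ and $\{y\le0\}$ are differentiable at every point of $B_{1/2}\times\{0\}$. The inclusion $\sigma\in\beta(u-\varphi)$ holds at each of these points, and*
$$|\sigma(x)-\sigma(x')|\le\frac{CK}{\log(2/|x-x'|)}\qquad\text{for }x,x'\in B_{1/2}.\tag{1.4}$$
*In particular, if $\beta(t)$ has length $J>0$, the sets $\{u-\varphi>t\}$ and $\{u-\varphi<t\}$ are at distance at least $e^{-CK/J}$ in $B_{1/2}$. The constant $C$ is universal.*

When the jumps of $\beta$ are not small, the same estimate yields Hölder continuity of the gradient.

**Theorem 1.2.** *Let $T$ be the set where $\beta$ is multivalued. Suppose that $\beta(t)$ has length at least $J\in(0,\infty]$ for every $t\in T$. Suppose also that, for some $\gamma\in(0,1]$, we have $|\beta(s)-\beta(t)|\le H|s-t|^\gamma$ whenever $[s,t]$ lies in the domain of $\beta$ and does not meet $T$. Then every solution of (B) or (I) satisfies*
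$$\|u\|_{C^{1,\alpha}(Q_{1/2}^\pm)}\le C\big(e^{CK/J}K+HK^\gamma\big),\qquad\alpha=\min\{\gamma,\alpha_*\},$$
*where $\alpha_*>0$ is universal and $C=C(n,\lambda,\Lambda,\gamma)$. In particular, for the Signorini graph, $\|u\|_{C^{1,\alpha_*}(Q^\pm_{1/2})}\le CK$ for every uniformly elliptic $F$.*

We do not determine the best exponent; it necessarily depends on the ellipticity (Remark 7.2). For fully nonlinear operators we only treat a flat interface. For the classical problem (1.1) we can also handle curved boundaries.

**Theorem 1.3.** *Let $\Omega\subset\mathbb R^{n+1}$ be bounded and smooth, let $f\in L^\infty(\Omega)$, and let $u\in H^2(\Omega)$ solve (1.1), with $\beta$ arbitrary. Then $\partial_\nu u$ is continuous on $\partial\Omega$, and*
$$|\partial_\nu u(z)-\partial_\nu u(z')|\le C(\Omega)\,\frac{\|\nabla u\|_{L^2(\Omega)}+\|f\|_{L^\infty(\Omega)}}{\log(1/|z-z'|)}\qquad\text{for }|z-z'|\le\tfrac12 .$$

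Our last result shows that Theorem 1.1, as well as the integrability exponent in Brezis' theorem, cannot be improved.

**Theorem 1.4.** *There are a continuous nondecreasing function $\beta$ and a solution of (B), with $F(D^2u)=\Delta u$ and $\varphi=0$, such that:*

1. *$\nabla_xu(\cdot,0)$ is discontinuous at the origin, and $u\notin W^{2,p}(Q^+_{1/2})$ for every $p>2$;*
2. *$|\sigma(x)-\sigma(x')|\ge1/\log(2/|x-x'|)$ for pairs of points $x\ne x'$ arbitrarily close to the origin.*

The proof in [CCF] relies on semiconvexity and on the Riesz transform, and neither is available here. We replace the first by a choice of contact points that exploits the monotonicity of $\beta$, and the second by the weak Harnack inequality. The alternative "either the Lipschitz constant drops or the solution is nearly affine" is familiar from the $p$-Laplace equation [E], and it appears for thin obstacles in [AM]. What is new is the linear estimate (1.3).

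Section 2 fixes the notation, and Section 3 contains the translation and barrier arguments. Theorems 1.1 and 1.2 are proved in Sections 4 and 5. Section 6 deals with curved boundaries, and Section 7 with examples.

## 2. Notation

We write $Q_r(x_0)=B_r(x_0)\times(-r,r)$ and $v:=u(\cdot,0)-\varphi$. Unless stated otherwise, $C$ and $c$ are positive universal constants. Uniform ellipticity means
$$\mathcal M^-(Y)\le F(X+Y)-F(X)\le\mathcal M^+(Y),$$
where $\mathcal M^\pm$ are the Pucci operators. We denote by $\underline S$ and $\overline S$ the classes of continuous viscosity solutions of $\mathcal M^+(D^2w)\ge0$ and $\mathcal M^-(D^2w)\le0$, and we put $S=\underline S\cap\overline S$. We use the following results.

**(F1)** If $F(D^2u_1)\ge0\ge F(D^2u_2)$ in an open set, then $u_1-u_2\in\underline S$ there [CC, Theorem 5.3].

**(F2)** Let $U'\Subset U$ be cylinders. There is a universal $p_0>0$ such that every nonnegative $w\in\overline S(U)$ satisfies $\|w\|_{L^{p_0}(U')}\le C\inf_{U'}w$. If $w\in\underline S(U)$ and $p>0$, then $\sup_{U'}w\le C\|w^+\|_{L^p(U)}$. Nonnegative functions in $S$ satisfy the Harnack inequality. Here $C$ also depends on $U$, $U'$ and $p$ [CC, Theorems 4.3 and 4.8].

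**(F3)** There is a universal $\alpha_1\in(0,1)$ such that solutions of $F(D^2w)=0$ in $Q_1$ satisfy $\|w\|_{C^{1,\alpha_1}(Q_{1/2})}\le C\|w\|_{L^\infty(Q_1)}$ [CC, Corollary 5.7]. The same estimate holds in half-cylinders for viscosity solutions with $\partial_yw=0$ on $\Pi$ [MS1].

We now define solutions. Let $E\subset B_1$ be open and $g\in\mathbb R$. We say that **$\sigma\ge g$ in $E$** if $g'\ge g$ whenever a function $\phi+g'|y|$, with $\phi\in C^2$, touches $u$ locally from above at a point of $E\times\{0\}$. We define **$\sigma\le g$ in $E$** symmetrically, by touching from below. For even $u$ these are the usual viscosity inequalities for $\partial_yu$.

A *solution* is a bounded continuous function that solves the equation off $\Pi$, such that $v$ takes values in the closure of the domain of $\beta$ and
$$\sigma\ge g\ \text{ in }\{v>t\},\qquad\sigma\le g\ \text{ in }\{v<t\},\qquad\text{whenever }g\in\beta(t).\tag{2.1}$$
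In case (B), $u$ is even and solves the reflected equation in $Q_1^-$. The domain of $\beta$ is an interval, so $\beta(t)\neq\emptyset$ whenever $t$ lies strictly between two values of $v$.

The class of problems is preserved by the rescaling $u(rz)/r$, by multiplication by a nonzero constant, and by subtracting an affine function of $x$ from both $u$ and $\varphi$. These operations may change $F$ and $\beta$, but not $\lambda$ and $\Lambda$.

**Remark 2.1.** If $\phi+g'|y|$ touches a function from below on $\Pi$ and $g'>0$, then so does $\phi+Ny^2$, for every $N$. This cannot happen for a function in $\overline S$. By this observation and its symmetric version, the thin obstacle problems of [MS2, FR] are covered by the graph (1.2).

Variational solutions are covered too. Let $j$ be convex with $\partial j=\beta$, and let $u$ be a local minimizer of
$$\tfrac12\int_{Q_1^+}|\nabla u|^2+\int_{B_1}j(u).$$
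The difference quotient argument of [B] gives $u\in H^2_{\rm loc}$ up to $\Pi$, with $\partial_yu\in\beta(u)$ almost everywhere. By monotonicity and Kato's inequality, the even extension of $(u(x+h,y)-u(x,y))^+$ is subharmonic. Hence $(\partial_eu)^+$ is subharmonic for every tangential $e$. It follows that $u$ has a locally Lipschitz trace and is continuous. Finally, if $g\in\beta(t)$, then $u-g|y|$ is subharmonic near $\{v>t\}$ and superharmonic near $\{v<t\}$, which gives (2.1).

## 3. Basic properties of the solution

We first compare $u$ with its tangential translates. The doubling of variables below is the standard one for Neumann conditions [CIL].

**Lemma 3.1.** *Let $u\in C(Q_1)$ solve the equation off $\Pi$, and be even in case (B). Let $E\subset B_1$ be open and $U=E\times(-1,1)$.*

*(i) If $\sigma\ge g$ in $E$, then $u-g|y|\in\underline S(U)$. In case (I), moreover, $F(D^2(u-g|y|))\ge0$ in $U$. The symmetric statements hold if $\sigma\le g$.*

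*(ii) If $E+h\subset B_1$, $\sigma\ge g_1$ in $E+h$ and $\sigma\le g_2$ in $E$, then*
$$u(x+h,y)-u(x,y)-(g_1-g_2)|y|\in\underline S(U).$$

*Proof.* (i) Only contact points on $\Pi$ need to be considered. Suppose that $\phi$ touches $u-g|y|$ strictly from above at such a point, with $\mathcal M^+(D^2\phi)<0$ nearby, or with $F(D^2\phi)<0$ nearby in case (I). For small $\varepsilon>0$, the function $u-(g-\varepsilon)|y|-\phi$ has a local maximum close to that point. This maximum is not on $\Pi$, because $\sigma\ge g$. It is not off $\Pi$ either, because of the equation.

(ii) Put $u_1=u(x+h,y)-g_1|y|$ and $u_2=u-g_2|y|$. In case (I) the claim follows from (i) and (F1).

In case (B), (F1) gives the claim off $\Pi$. Suppose that $\phi$ touches $u_1-u_2$ strictly from above at $z_0\in\Pi$, with $\mathcal M^+(D^2\phi)<0$ nearby. Since $\mathcal M^+$ is convex and invariant under reflection, we may replace $\phi$ by its even part. Let $D$ be a small closed upper half-cylinder centred at $z_0$, and let $(z_*,z_*')$ maximize
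$$u_1(z)-u_2(z')-\phi(z)-\frac{|z-z'|^2}{\kappa}+\varepsilon(y+y')$$
on $D\times D$. Both points tend to $z_0$ as $\varepsilon,\kappa\to0^+$.

If $y_*=0$, then $u_1$ is touched from above at $z_*$ by a $C^2$ function plus $-(2y_*'/\kappa+\varepsilon)|y|$. This contradicts $\sigma\ge g_1$. If $y'_*=0$, then $u_2$ is touched from below at $z_*'$ by a $C^2$ function plus $(2y_*/\kappa+\varepsilon)|y|$. This contradicts $\sigma\le g_2$. Hence $y_*,y_*'>0$, and
$$z\mapsto u_1(z)-u_2(z-z_*+z_*')-\phi(z)+2\varepsilon y$$
has a local maximum at $z_*$. Near $z_*$, both $u_1$ and the translate of $u_2$ solve the equation. So (F1) gives $\mathcal M^+(D^2\phi(z_*))\ge0$, a contradiction. ∎

**Lemma 3.2.** *Let $u$ be a solution, with $|\nabla\varphi|\le\eta$ in $B_1$. For $0<|h|\le1/16$, set $w_h=(u(x+h,y)-u(x,y))/|h|$. Then $\max\{w_h,\eta\}\in\underline S(Q_{15/16})$. Consequently, $|\nabla_xu|\le CK$ in $Q_{3/4}\setminus\Pi$.*

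*Proof.* Off $\Pi$ we have $w_h\in S$. If $w_h(x,0)>\eta$, then $v(x+h)>v(x)$. Choose $t$ strictly between these values and $g\in\beta(t)$. By (2.1), $\sigma\ge g$ near $x+h$ and $\sigma\le g$ near $x$. Lemma 3.1(ii) shows that $w_h\in\underline S$ near $(x,0)$, which proves the first claim.

Interior estimates give $|w_h|\le CK/|y|$ in $Q_{7/8}\setminus\Pi$. We now take $\eta=\|\nabla\varphi\|_{L^\infty}$, apply the local maximum principle in (F2) with $p=1/2$, and let $h\to0$. ∎

The next lemma is our version of the barrier argument of [CCF]. It shows that the tangential Lipschitz constant alone controls the oscillation of the flux.

**Lemma 3.3.** *Let $u$ be a solution in a neighbourhood of $\overline Q_1$. Let $m>0$ bound $|\nabla_xu|$ in $Q_1\setminus\Pi$, as well as $|\nabla\varphi|$ and $|D^2\varphi|$ in $B_1$. Set*
$$a^\pm=u(0,\pm1)-u(0,0),\qquad a=\tfrac12(a^++a^-),\qquad\zeta=u-u(0,0)-a^\pm|y|\ \text{ in }\overline{Q_1^\pm}.$$
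*Then:*

*(i) $|\zeta|\le Cm$ in $Q_1$;*

*(ii) $|\zeta(x,y)-\zeta(x,0)|\le Cm|y|^{1/2}$ in $Q_{3/4}$;*

*(iii) $a-Cm\le\sigma\le a+Cm$ in $B_{1/2}$.*

*Proof.* By symmetry it suffices to prove the upper bounds. Let
$$P(x,y)=|x|^2+A|y|(2-|y|),\qquad A=(n\Lambda+1)/\lambda,$$
so that $\mathcal M^+(D^2P)<0$ off $\Pi$.

**Step 1: Proof of (i).** The maximum of $\zeta-2mP$ on $\overline{Q_1^\pm}$ is attained on the boundary. It is not attained where $|x|=1$, since the value at $(0,y)$ is larger by at least $m$. It is therefore attained where $|y|\in\{0,1\}$, and there $\zeta\le m$. This gives (i).

**Step 2: A barrier.** Let $x_1\in B_{3/4}$, $s\ge0$, $b\ge m$ and $|p|\le b$. We claim that the bound
$$\zeta(x,0)\le\zeta(x_1,0)+s+p\cdot(x-x_1)+b|x-x_1|^2\quad\text{in }B_1\tag{3.1}$$
implies
$$\zeta(x,y)\le\zeta(x_1,0)+s+p\cdot(x-x_1)+Cb\,P(x-x_1,y)\quad\text{in }Q_1.\tag{3.2}$$
Indeed, $P(x-x_1,y)\ge1/16$ on $\partial Q_1$. By (i), for large $C$ inequality (3.2) holds on $\partial Q_1^\pm$. The maximum principle gives the claim.

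For $\tau\in(0,1)$, the Lipschitz bound gives (3.1) with $p=0$, $s=m\sqrt\tau$ and $b=m/\sqrt\tau$. Evaluating (3.2) at $(x_1,\pm\tau)$ proves (ii).

**Step 3: Proof of (iii).** Suppose that $\phi+g|y|$ touches $u$ from below at $(x_0,0)$, with $x_0\in B_{1/2}$. Let $x_1$ maximize $v(x)-16m|x-x_0|^2$ on $\overline B_1$. Since $v$ is $2m$-Lipschitz, we have $|x_1-x_0|\le1/8$. The maximality of $x_1$ and Taylor's formula for $\varphi$ give (3.1) with $s=0$, $b=17m$ and $|p|\le5m$.

Now $a^\pm|y|=a|y|+\frac12(a^+-a^-)y$ in $Q_1^\pm$. So (3.2) says that $u$ is touched from above at $(x_1,0)$ by a smooth function plus $g_1|y|$, where $g_1=a+Cm$. There are two cases.

**Case a: $x_1=x_0$.** The two test functions are ordered and agree at $(x_0,0)$. Hence $g\le g_1$.

**Case b: $x_1\ne x_0$.** Then $v(x_1)>v(x_0)$. Choose $t$ strictly between these values and $g_*\in\beta(t)$. By (2.1), $g\le g_*\le g_1$.

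In both cases $g\le a+Cm$. ∎

## 4. Separation of phases and continuity of the flux

For a ball $B_r(x_0)$, let $\overline\sigma$ be the infimum of the $g$ for which $\sigma\le g$ in the ball. Let $\underline\sigma$ be the supremum of the $g$ for which $\sigma\ge g$ there. Lemma 3.1(ii), with $h=0$, shows that $\underline\sigma\le\overline\sigma$, because a negative multiple of $|y|$ does not belong to $\underline S$. We set
$$I(x_0,r)=[\underline\sigma,\overline\sigma],\qquad\omega(x_0,r)=\overline\sigma-\underline\sigma,\qquad M(x_0,r)=\sup_{Q_r(x_0)\setminus\Pi}|\nabla_xu-\nabla\varphi(x_0)| .$$
The interval $I$ shrinks when the ball does, and $M$ is nondecreasing in $r$. We omit $x_0$ when it is the origin, and we write $|\beta(t)|$ for the length of $\beta(t)$. From now on $\rho=1/20$.

The following proposition is the main step of the paper.

**Proposition 4.1.** *Let $u$ be a solution in a neighbourhood of $\overline Q_1$, with $\nabla\varphi(0)=0$ and $|D^2\varphi|\le\eta$ in $B_1$. Then*
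$$\omega(\rho)+\min\big\{M(1),|\beta(v(0))|\big\}\le C\big(M(1)-M(\rho)+\eta\big).$$

We also need a linear approximation lemma, whose proof follows the usual compactness scheme of [CC].

**Lemma 4.2.** *There are universal $\theta,\alpha_0\in(0,1/2]$ with the following property. Let $u$ be as in Lemma 3.1, and suppose that $g-\omega\le\sigma\le g+\omega$ in $B_r$, for some numbers $g$ and $\omega\ge0$. Then*
$$\mathcal E(s):=\frac1s\,\min_{L\ \rm affine}\big\|u-g|y|-L\big\|_{L^\infty(Q_s)}$$
*satisfies $\mathcal E(\theta r)\le\theta^{\alpha_0}\mathcal E(r)+C\omega$.*

We postpone both proofs and first deduce the main theorem.

*Proof of Theorem 1.1.* **Step 1: The flux.** Let $x_0\in B_{5/8}$, $r_k=\rho^k/8$ and $M_k=M(x_0,r_k)$. By Lemma 3.2, $M_0\le CK$. We subtract $\nabla\varphi(x_0)\cdot x$ from $u$ and $\varphi$, and rescale $Q_{r_k}(x_0)$ to $Q_1$. Proposition 4.1 gives
$$\omega(x_0,r_{k+1})+\min\big\{M_k,|\beta(v(x_0))|\big\}\le C\big(M_k-M_{k+1}+Kr_k\big).\tag{4.1}$$
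Summing over $k$, we obtain
$$\sum_{k\ge1}\omega(x_0,r_k)\le CK .\tag{4.2}$$
The terms are nonincreasing, so $\omega(x_0,r_k)\le CK/k$.

The intervals $I(x_0,r)$ therefore shrink to a single number, which we call $\sigma(x_0)$. Lemma 3.3(iii) gives $|\sigma(x_0)|\le CK$. If $x\in B_r(x_0)\cap B_{5/8}$, then $\sigma(x)\in I(x_0,r)$. This proves (1.4) for the function just defined.

By (2.1), we have $(\sigma(x_0)-g)(v(x_0)-t)\ge0$ whenever $g\in\beta(t)$. Since $\beta$ is maximal, $\sigma(x_0)\in\beta(v(x_0))$. If $v(x)>t>v(x')$, it follows that $\sigma(x)-\sigma(x')\ge|\beta(t)|$. The separation statement now follows from (1.4).

**Step 2: Differentiability.** We apply Lemma 4.2 at $x_0$, with $g=\sigma(x_0)$ and radii $s_k=\theta^kr_1$. This gives
$$\mathcal E(s_{k+1})\le\theta^{\alpha_0}\mathcal E(s_k)+C\omega(x_0,s_k).\tag{4.3}$$
By (4.2) and the monotonicity of $\omega$, we have $\sum_k\omega(x_0,s_k)\le CK$. Since $\mathcal E(s_0)\le CK$, also $\sum_k\mathcal E(s_k)\le CK$.

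The optimal affine functions at two consecutive scales differ by at most $Cs_k\mathcal E(s_k)$ in $Q_{s_{k+1}}(x_0)$. They therefore converge to an affine function $L_{x_0}$ with $|\nabla L_{x_0}|\le CK$, and
$$\big\|u-\sigma(x_0)|y|-L_{x_0}\big\|_{L^\infty(Q_{s_k}(x_0))}\le Cs_k\sum_{i\ge k}\mathcal E(s_i)=o(s_k).\tag{4.4}$$
In case (B), $L_{x_0}$ does not depend on $y$, because $u$ is even. So $u$ is differentiable from each side at $(x_0,0)$, and $\sigma(x_0)$ is its flux in the classical sense.

Finally, (4.4) gives $|u-u(x_0,0)|\le CKs$ in $Q_s(x_0)$. Interior estimates then give $|\nabla u(x_0,y)|\le CK$ for $0<|y|<1/2$. ∎

*Proof of Proposition 4.1.* Fix any $\delta>M(1)-M(\rho)+\eta$. It suffices to bound the left-hand side by $C\delta$. Let $\varepsilon\in(0,1/100)$ be a universal constant, to be chosen in Step 2.

If $\delta\ge\varepsilon M(1)$, we apply Lemma 3.3(iii) with $m=M(1)+\delta$. Then both $\omega(\rho)$ and $M(1)$ are at most $C\delta/\varepsilon$, as required.

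We may therefore assume that $\delta<\varepsilon M(1)$. After multiplying by a constant,
$$M(1)=1,\qquad|\nabla\varphi|\le\eta<\delta<\varepsilon\ \text{ in }B_1 .$$

**Step 1: One derivative is almost constant off $\Pi$.** Since $M(\rho)>1-\delta$, there are $z_0\in Q_\rho\setminus\Pi$ and a unit vector $e\in\mathbb R^n$ with $\partial_eu(z_0)>1-\delta$. We claim that, for every $\tau\in(0,1/2]$,
$$0\le1-\partial_eu\le C_\tau\delta\quad\text{on }\overline B_{3/4}\times\{\tau\},\tag{4.5}$$
where $C_\tau$ depends only on $\tau,n,\lambda,\Lambda$.

By Lemma 3.2, for small $s>0$ the function $1-\max\{w_{se},\eta\}$ is nonnegative and belongs to $\overline S(Q_{15/16})$. Its value at $z_0$ is less than $\delta$. We apply the weak Harnack inequality and let $s\to0$. Since $1-\partial_eu\le3(1-\max\{\partial_eu,\eta\})$, this gives
$$\|1-\partial_eu\|_{L^{p_0}(Q_{7/8})}\le C\delta .$$
The function $1-\partial_eu$ is nonnegative and belongs to $S(Q_1^+)$, being a locally uniform limit of the functions $1-w_{se}$. The Harnack inequality on $\overline B_{3/4}\times[\tau,3/4]$ now gives (4.5).

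**Step 2: Three ordered balls.** Let $x\in\{0,-e/4\}$. We integrate (4.5) in the direction $e$ and use Lemma 3.3(ii) with $m=1$. This yields
$$v(x+e/4)-v(x)\ge\tfrac14-C_\tau\delta-C\sqrt\tau-\eta .$$
We choose first $\tau$ and then $\varepsilon$ so that the right-hand side is at least $1/5$.

Put $t^\pm=v(0)\pm1/10$. Since $v$ is $2$-Lipschitz and $\rho=1/20$,
$$v<t^-\ \text{ in }B_\rho(-e/4),\qquad t^-<v<t^+\ \text{ in }B_\rho,\qquad v>t^+\ \text{ in }B_\rho(e/4).$$
Choose $g^\pm\in\beta(t^\pm)$ and set $\ell=g^+-g^-\ge0$. By (2.1),
$$\sigma\le g^-\ \text{ in }B_\rho(-e/4),\qquad g^-\le\sigma\le g^+\ \text{ in }B_\rho,\qquad\sigma\ge g^+\ \text{ in }B_\rho(e/4).\tag{4.6}$$
In particular $\omega(\rho)\le\ell$. By monotonicity, also $|\beta(v(0))|\le\ell$.

**Step 3: We show that $\ell\le C\delta$.** In $Q_\rho(-e/4)$ consider
$$W(x,y)=\tfrac12-u(x+e/2,y)+u(x,y).$$
This function is nonnegative, because $M(1)=1$. By (4.6) and Lemma 3.1(ii), $W+\ell|y|\in\overline S$. Since $W+\ell|y|\ge\ell|y|$, the weak Harnack inequality gives
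$$W+\ell|y|\ge c\,\ell\quad\text{in }Q_{\rho/2}(-e/4).$$
At the universal height $\tau'=\min\{c/2,\rho/4\}$ we deduce from (4.5) that
$$\frac c2\,\ell\le W(-e/4,\tau')=\int_{-1/4}^{1/4}\big(1-\partial_eu(se,\tau')\big)\,ds\le C_{\tau'}\delta .$$
This completes the proof. ∎

*Proof of Lemma 4.2.* Take $\alpha_0=\alpha_1/2$. We fix $\theta$ below and then choose a small universal $\varepsilon$. If $\omega\ge\varepsilon\mathcal E(r)$, then $\mathcal E(\theta r)\le\mathcal E(r)/\theta\le\omega/(\varepsilon\theta)$, and we are done.

Otherwise we subtract $g|y|$ and the optimal affine function, which can be taken even in case (B), and we rescale. It then suffices to show that
$$|u|\le1\ \text{ in }Q_1,\qquad-\varepsilon\le\sigma\le\varepsilon\ \text{ in }B_1$$
imply $\mathcal E(\theta)\le\theta^{\alpha_0}$, with $g=0$.

Suppose that this fails for sequences $u_k$, $F_k$ and $\varepsilon_k\to0$. By Lemma 3.1(i), $u_k+\varepsilon_k|y|\in\underline S$ and $u_k-\varepsilon_k|y|\in\overline S$. On any ball of radius $s$ in $Q_1$, the weak Harnack inequality then shows that halving the radius reduces the oscillation of $u_k$ by a universal factor, up to an error $C\varepsilon_ks$. The $u_k$ are therefore locally equicontinuous. Along a subsequence, $u_k\to u_\infty\in S(Q_1)$ and $F_k\to F_\infty$ locally uniformly.

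In case (I), Lemma 3.1(i) and stability give $F_\infty(D^2u_\infty)=0$ in $Q_1$. In case (B), $u_\infty$ is even and solves the equation in $Q_1^+$. Since $u_\infty\in S(Q_1)$, it has zero flux in the viscosity sense, by the first observation in Remark 2.1.

In both cases (F3) shows that the quantity $\mathcal E(\theta)$ of $u_\infty$ is at most $C\theta^{\alpha_1}$. We fix $\theta$ so that $C\theta^{\alpha_1}\le\frac12\theta^{\alpha_0}$, and we reach a contradiction for large $k$. ∎

## 5. $C^{1,\alpha}$ regularity

*Proof of Theorem 1.2.* **Step 1: Decay at the levels where $\beta$ jumps.** Let $x_1\in B_{5/8}$ satisfy $v(x_1)\in T$, and put $M_k=M(x_1,r_k)$. By (4.1),
$$\min\{M_k,J\}\le C(M_k-M_{k+1}+Kr_k).$$
The right-hand sides have sum at most $CK$, and $M_k$ is nonincreasing. Hence $M_k<J$ for all $k\ge k_0$, where $k_0\le CK/J$. For these $k$,
$$M_{k+1}\le(1-c)M_k+Kr_k ,$$
and we may assume that $1-c\ge2\rho$. It follows that $M_k\le CK(1-c)^{k-k_0}$ for every $k$. Using (4.1) again, we find a universal $\alpha_2>0$ such that
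$$\omega(x_1,r)\le Ce^{CK/J}Kr^{\alpha_2}\qquad\text{for }r\le r_1 .\tag{5.1}$$

**Step 2: Hölder continuity of the flux.** Let $x_0\in B_{1/2}$ and $r\le r_1/2$. If $B_r(x_0)$ contains a point $x_1$ with $v(x_1)\in T$, we use $\omega(x_0,r)\le\omega(x_1,2r)$ and (5.1).

Otherwise $v(B_r(x_0))$ is an interval of length at most $CKr$ that does not meet $T$. It lies in the domain of $\beta$, since $\sigma\in\beta(v)$. The flux is classical by Step 2 of the proof of Theorem 1.1, so
$$\omega(x_0,r)\le\operatorname*{osc}_{B_r(x_0)}\sigma\le H(CKr)^\gamma .$$
Set $\alpha_*=\min\{\alpha_2,\alpha_0/2\}$ and $\alpha=\min\{\gamma,\alpha_*\}$. In both cases
$$\omega(x_0,r)\le CNr^\alpha,\qquad N:=e^{CK/J}K+HK^\gamma .$$

**Step 3: Conclusion.** Since $\alpha\le\alpha_0/2$, (4.3) gives $\mathcal E(s_k)\le CNs_k^\alpha$. By (4.4),
$$\big|u(z)-\sigma(x_0)|y|-L_{x_0}(z)\big|\le CN|z-(x_0,0)|^{1+\alpha}$$
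for every $x_0\in B_{1/2}$ and $z\in Q_1$.

Let $L^+_{x_0}=L_{x_0}+\sigma(x_0)y$. Comparing the expansions at two points gives $|\nabla L^+_{x_0}-\nabla L^+_{x_0'}|\le CN|x_0-x_0'|^\alpha$. Next we apply the interior estimate (F3) to $u-L_{x_0}^+$ in the ball of radius $y/2$ centred at $(x_0,y)$. This gives $|\nabla u(x_0,y)-\nabla L_{x_0}^+|\le CNy^\alpha$, and it bounds the $C^\alpha$ seminorm of $\nabla u$ by $CN$ on the concentric ball of radius $y/4$. Together these inequalities give the estimate in $Q^+_{1/2}$. The lower half is treated in the same way. ∎

## 6. Curved boundaries

We now approximate a solution of (1.1) by solutions of the flat problem. In this section constants may depend on $\Omega$, and all radii are small in terms of $\Omega$.

*Proof of Theorem 1.3.* We may assume that $\|\nabla u\|_{L^2}+\|f\|_{L^\infty}\le1$. Fix $z_0\in\partial\Omega$. We flatten the boundary by a smooth diffeomorphism that sends $z_0$ to the origin and whose differential at $z_0$ is an isometry. With $\sigma=-\partial_\nu u$, the equation becomes
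$$\int_{Q_r^+}\mathbb A\nabla u\cdot\nabla\psi+\int_{B_r}\mu\,\sigma\psi=\int_{Q_r^+}\tilde f\psi\tag{6.1}$$
for all $\psi\in H^1(Q_r^+)$ vanishing on $\partial Q_r^+\setminus\Pi$. Here $\mathbb A$ and $\mu$ are smooth, $\mathbb A(0)=\mathrm{Id}$, $\mu(0)=1$ and $|\tilde f|\le C$. We write $\|w\|_r$ for the root mean square of $w$ on $Q_r^+$.

**Step 1: Comparison with the flat problem.** Let $u_r$ minimize $\frac12\int_{Q_r^+}|\nabla w|^2+\int_{B_r}j(w)$ among the functions equal to $u$ on $\partial Q_r^+\setminus\Pi$, and put $\psi=u-u_r$. Minimality and the inclusion $\sigma\in\partial j(u)$ give
$$\int_{Q_r^+}|\nabla\psi|^2\le\int_{Q_r^+}\nabla u\cdot\nabla\psi+\int_{B_r}\sigma\psi .$$
We eliminate the last term by testing (6.1) with $\psi/\mu$. Since $|\mathbb A/\mu-\mathrm{Id}|\le Cr$, the Poincaré inequality yields
$$\|\nabla u-\nabla u_r\|_r\le Cr\big(\|\nabla u\|_r+1\big).\tag{6.2}$$

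**Step 2: Estimates for $u_r$.** Put $m_r=\sup_{Q^+_{r/2}}|\nabla_xu_r|$. By Remark 2.1, $u_r$ solves (B) and $m_r\le C\|\nabla u_r\|_r$. By Lemma 3.3(i), there is a number $a_r$ such that $\zeta=u_r-u_r(0)-a_r|y|$ is bounded by $Cm_rr$ in $Q_{r/2}$. The function $\zeta$ solves (B) with a translated graph, so Theorem 1.1 gives
$$|\nabla u_r-a_re_{n+1}|\le Cm_r\quad\text{in }Q_{r/4}^+,\tag{6.3}$$
together with the logarithmic modulus for the flux of $\zeta$.

The function $\partial_y\zeta$ is bounded and harmonic, with the flux as its boundary value. For $s\le r/64$, its oscillation on $Q_s^+$ is thus at most that of the flux on $B_{\sqrt{sr}}$, plus $Cm_r\sqrt{s/r}$. Therefore
$$\operatorname*{osc}_{Q_s^+}\partial_yu_r\le\frac{Cm_r}{\log(r/s)} .\tag{6.4}$$

**Step 3: A uniform bound for $m_r$.** By (6.2) and (6.3), $|\nabla u_r|\le C(\|\nabla u\|_r+1)$ in $Q^+_{r/4}$. Hence, for $\vartheta\le1/4$,
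$$\|\nabla u\|_{\vartheta r}+1\le\big(C+C\vartheta^{-(n+1)/2}r\big)\big(\|\nabla u\|_r+1\big).$$
We fix $\vartheta$ small. For all small $r$ the first factor on the right is then at most $\vartheta^{-1/2}$. Iteration gives $\|\nabla u\|_r\le Cr^{-1/2}$, and so
$$\|\nabla u-\nabla u_r\|_r\le Cr^{1/2},\qquad|\nabla u_r|\le Cr^{-1/2}\ \text{ in }Q_{r/4}^+ .\tag{6.5}$$
For a tangential unit vector $e$, the even extension of $(\partial_eu_{r/2}-m_r)^+$ is subharmonic, by Remark 2.1. In $Q^+_{r/2}$ it is at most $|\nabla u_{r/2}-\nabla u_r|$. The mean value inequality and (6.5) give $m_{r/2}\le m_r+Cr^{1/2}$. Summing, we obtain $m_r\le C$ for all small $r$.

**Step 4: Conclusion.** For $z\in\partial\Omega$, let $q(z,s)$ be the average of $-\nabla u\cdot\nu(z)$ over the points of $\Omega$ at distance less than $s$ from $z$. Set $\kappa=1/(4n+4)$ and $r=s^{1-\kappa}$. Suppose that $|z-z_0|\le s$ and $s^{1+\kappa}\le s'\le s$.

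In the flat variables, the set defining $q(z,s')$ lies in $Q^+_{Cs}$ and has measure at least $c(s')^{n+1}$. On this set the integrand differs from $\partial_yu$ by at most $Cs|\nabla u|$. By (6.5), replacing $u$ with $u_r$ in the average costs at most
$$C(r/s')^{(n+1)/2}r^{1/2}\le Cs^{1/8},$$
and moreover $s|\nabla u_r|\le Cs^{1/2}$. Now (6.4) and Step 3 give
$$|q(z,s')-q(z_0,s)|\le\frac{C}{\log(1/s)} .\tag{6.6}$$

We use (6.6) with $z=z_0$ along the radii $s^{(1+\kappa)^k}$. The errors form a geometric series. Hence $q(z_0,s)$ converges as $s\to0$, and it differs from its limit by at most $C/\log(1/s)$. Applying (6.6) with $s'=s=|z-z_0|$ shows that the limit has the stated modulus at small distances. Larger distances follow because $q(\cdot,s)$ is bounded for fixed $s$. Since $\nabla u\in H^1(\Omega)$, the limit equals $-\partial_\nu u$ almost everywhere on $\partial\Omega$. ∎

## 7. Optimality

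The example below adapts the classical construction of a bounded discontinuous logarithmic potential.

*Proof of Theorem 1.4.* It suffices to consider $n=1$, since we can add dummy variables. Put $x_k=2^{-k}$ and $d_k=e^{-4^k}$. For $\xi=x+iy$ with $y\ge0$, define
$$G(\xi)=3+\sum_{k\ge1}4^{-k}\log(\xi-x_k+id_k),$$
with arguments in $(0,\pi)$. The function $G$ is holomorphic for $y>0$, and it is continuous up to the real axis away from the origin. Its imaginary part is continuous on the whole closed half-plane, by uniform convergence.

We have $|\xi-x_k+id_k|\ge\max\{d_k,|\xi-x_k|\}$, and the discs $\{|\xi-x_k|<x_k/4\}$ are pairwise disjoint. Hence
$$\operatorname{Re}G\ge3-1-\sum_{k\ge1}4^{-k}\log(4/x_k)\ge1 .$$
Also, $\operatorname{Re}G$ is bounded above on bounded sets.

Let $u$ be the real part of a primitive of $G$, so that $\partial_xu-i\partial_yu=G$. Then $u$ is harmonic and locally Lipschitz up to the real axis, and its trace is strictly increasing. Its flux
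$$\sigma(x)=-\sum_{k\ge1}4^{-k}\arg(x-x_k+id_k)$$
is continuous and increasing. So $\beta:=\sigma\circ u(\cdot,0)^{-1}$ is a continuous nondecreasing function on $\mathbb R$, and $u$ solves (B).

For $x<0$ we have
$$\partial_xu(x,0)\ge3-\sum_{k\ge1}4^{-k}\log(1/x_k)>5/2 .$$
At $x=x_k$, the $k$-th term of the series for $\operatorname{Re}G$ equals $-1$ and all the others are negative. Hence $\partial_xu(x_k,0)\le2$, and $\partial_xu$ is discontinuous at the origin. By the Sobolev embedding in the plane, $u\notin W^{2,p}(Q^+_{1/2})$ for $p>2$. Finally,
$$\sigma(x_k+d_k)-\sigma(x_k-d_k)\ge\frac\pi2\,4^{-k}=\frac{\pi}{2\log(1/d_k)},$$
which proves the second assertion. ∎

**Remark 7.1.** The separation distance in Theorem 1.1 also has the right order. For $d\in(0,1/2)$, let
$$\partial_xu-i\partial_yu=\frac J\pi\operatorname{arccosh}(\xi/d),\qquad u(0)=0 .$$
The trace of $u$ vanishes exactly on $[-d,d]$ and has the sign of $x$ elsewhere. The flux equals $0$ for $x>d$, equals $-J$ for $x<-d$, and lies between these values on $[-d,d]$. So $u$ solves (B) for a graph with a single jump of length $J$. Since $K\le CJ\log(2/d)$, the two phases are at distance $2d\le4e^{-cK/J}$.

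**Remark 7.2.** The exponent $\alpha_*$ must depend on the ellipticity, as the well-known solutions of the oblique Signorini problem show. For $\alpha\in(0,1)$, consider in polar coordinates
$$w=-r^{1+\alpha}\sin\big((1+\alpha)(\pi-\vartheta)\big).$$
On the real axis, $w=\sin(\pi\alpha)\,x_+^{1+\alpha}$ and $\partial_yw+\cot(\pi\alpha)\,\partial_xw=-(1+\alpha)(-x)_+^\alpha$. Hence $w(x+y\cot\pi\alpha,\,y)$ solves (B) with the graph (1.2) and a linear operator, and it is no better than $C^{1,\alpha}$.
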